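\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Classical solutions to overdetermined systems]{The critical number of equations for classical solutions to overdetermined systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
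\subjclass[2020]{35N10, 35A01, 35A09, 58J99}
\keywords{Overdetermined systems, convex integration, $h$-principle, Nash--Kuiper theorem}

\begin{document}

\begin{abstract}
A generic system of partial differential equations with more equations than unknowns has no smooth solution. We determine the corresponding threshold for classical solutions, that is, $C^r$ solutions of a system of order $r$. For $m\ge2$ unknown functions of $n\ge2$ variables it is $m+n-2$. An open set of systems with at most that many equations has classical solutions, and a generic system with more equations has none. Below the threshold, a generic system satisfies a local $h$-principle at every interior point of its non-elliptic region. Thus the Nash--Kuiper phenomenon requires no special structure. Existence is proved by convex integration, and non-existence by a regularity theorem for non-elliptic systems.
\end{abstract}

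\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper asks how many differential equations can be imposed on a map before classical solutions disappear. We consider systems of $s\ge1$ equations of order $r\ge1$,
\begin{equation}\label{eq sys}
\Phi(x,u,Du,\dots,D^ru)=0\qquad\text{for } x\in\Omega\subset\R^n,
\end{equation}
for a map $u:\Omega\to\R^m$. Unless stated otherwise, $m,n\ge2$. A \emph{classical solution} is a $C^r$ map which satisfies \eqref{eq sys} on some nonempty open set $\Omega$.

Let $S^r$ be the space of symmetric $r$-tensors on $\R^n$. The derivative $D^ru(x)$ lies in $\cA:=\R^m\otimes S^r$, normed so that $|a\otimes\xi^r|=|a||\xi|^r$. We write the points of the jet space $J$ as $p=(x,y,A)$, where $A\in\cA$ and $y$ collects the derivatives of order less than $r$. The jet of $u$ is denoted by $ju(x)$, and $p+W:=(x,y,A+W)$ for $W\in\cA$. We take $\Phi\in C^\infty(J,\R^s)$, with the topology of locally uniform convergence of all derivatives. A property is \emph{generic} if it holds on a countable intersection of dense open sets.

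For smooth solutions, a count of Taylor coefficients shows that a generic system with $s>m$ has none. This count uses many derivatives and does not apply to classical solutions. Nash \cite{Nash} and Kuiper \cite{Kuiper} discovered that the distinction matters: the $n(n+1)/2$ equations of isometric immersion have an abundance of $C^1$ solutions already for $m=n+1$.

Gromov \cite{Gromov73,PDR} turned their method into the theory of convex integration; see also Spring \cite{Spring} and the surveys \cite{Gromov17,DS}. The general theory builds solutions from loops in the intersections of $\{\Phi=0\}$ with the $m$-dimensional spaces $p+\R^m\otimes\xi^r$. These intersections are typically discrete when $s\ge m$. So the theory covers underdetermined systems, together with some determined and overdetermined ones of a special form. This leaves a basic question. \emph{Can an overdetermined system without special structure have classical solutions, and if so, with how many equations?} We show that it can, with up to $m+n-2$ equations and no more.

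Our condition for existence involves the first two derivatives of $\Phi$ in $A$:
\[
\sigma_p(W):=D_A\Phi(p)W,\qquad q_p(W):=\tfrac12D_A^2\Phi(p)(W,W).
\]
A pair of unit vectors $(a,\xi)\in\R^m\times\R^n$ is \emph{characteristic} at $p$ if $\sigma_p(a\otimes\xi^r)=0$. The jet $p$ is \emph{elliptic} if there is no such pair. A characteristic pair is \emph{persistent} if, for every sequence $p_k\to p$, it is the limit of characteristic pairs at $p_k$ (for $k$ large). It is \emph{regular} if the map $(a,\xi)\mapsto\sigma_p(a\otimes\xi^r)$ has surjective differential there. Regular pairs are persistent by the implicit function theorem.

\begin{definition}\label{def cone}
A vector $\ell\in\R^s$ is \emph{active} at $p$ if there are a persistent characteristic pair $(a,\xi)$ at $p$ and a vector $c\in\R^m$ such that
\begin{equation}\label{eq active}
\ell\cdot q_p(a\otimes\xi^r)>0,\qquad \ell\cdot\sigma_p(c\otimes\xi^r)\ne0.
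\end{equation}
We denote by $\cC(p)$ the set of $e\in\R^s$ such that every $\ell\neq0$ with $\ell\cdot e\ge0$ is active at $p$.
\end{definition}

\subsection{Main results}
We use the following local form of the $h$-principle.

\begin{definition}\label{def flex}
The system is \emph{flexible} at $p\in\Phi^{-1}(0)$ if for every neighborhood $U$ of $p$ there are a ball $B\subset\R^n$ and a nonempty open subset of $C^r(\overline B,\R^m)$ each of whose elements is a $C^{r-1}$ limit of classical solutions $v$ on $B$ with $jv(B)\subset U$.
\end{definition}

\begin{theorem}\label{thm critical}
Let $m,n\ge2$ and $r\ge1$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $s>m$, a generic system has no $C^\infty$ solution.
\item If $s\le m+n-2$, there is a nonempty open set of systems each of which is flexible at some jet, and in particular has classical solutions.
\item If $s\ge m+n-1$, a generic system has no classical solution.
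\end{enumerate}
\end{theorem}

Part (i) is the standard count, which we include for comparison. Strictly below the critical number, ellipticity is generically the only obstruction to flexibility.

\begin{theorem}\label{thm dichotomy}
Let $s\le m+n-3$. For generic $\Phi$, the set $\cR=\Phi^{-1}(0)$ is a submanifold of $J$, and the system is flexible at every point of the interior, relative to $\cR$, of the set of non-elliptic jets. It is flexible at no elliptic jet.
\end{theorem}

\begin{corollary}\label{cor odd}
Let $r$ be odd and $m<s<n$. Then a generic system has no smooth solution, but it is flexible at every point of $\cR$.
\end{corollary}

This applies, for instance, to three first order equations for two functions of four variables. The existence statements come from the next theorem, which assumes neither genericity nor any relation between $m$, $n$ and $s$.

\begin{theorem}\label{thm criterion}
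Let $\cK\subset J\times\R^s$ be a compact set such that $e\in\cC(p)$ for all $(p,e)\in\cK$. There are $\delta_0,C_0>0$ with the following property. Let $\Omega\subset\R^n$ be open and $u\in C^r(\Omega,\R^m)$. Let $e:\Omega\to\R^s$, $\delta:\Omega\to(0,\delta_0]$ and $\ep:\Omega\to(0,\infty)$ be continuous, with $\dist((ju,e),\cK)\le\delta_0$ in $\Omega$. Then there is $v\in C^r(\Omega,\R^m)$ such that, at every point of $\Omega$,
\[
\Phi(jv)=\Phi(ju)+\delta e,\qquad |D^r(v-u)|\le C_0\sqrt\delta,\qquad |D^i(v-u)|\le\ep\quad(i<r).
\]
\end{theorem}

\begin{remark}
We do not treat the scalar case $m=1$, in which no vector is active. Some difference is to be expected there, since $C^1$ solutions of a Hamilton--Jacobi equation are viscosity solutions \cite{CL}. We make no claim about the H\"older continuity of $D^rv$, and at $s=m+n-2$ we do not classify the flexible jets.
\end{remark}

The continuity of $D^ru$ is essential to the problem. If the gradient may jump, convex integration gives non-affine Lipschitz solutions of $Du\in K$ even for certain finite sets $K$ without rank-one connections; see \cite{Kirchheim}, and \cite{MS} for the method. B\"ar and Hanke \cite{BH} solve strongly overdetermined equations on dense open subsets of the domain, whereas our solutions satisfy the equations everywhere. On the rigid side, the regularizing effect of ellipticity is classical \cite{Morrey,Sverak}, and Lamy, Lorent and Peng \cite{LLP} proved regularity for inclusions into certain non-elliptic curves in $\R^{2\times2}$. We know of no earlier construction of classical solutions for an open set of overdetermined systems.

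The closest construction is that of Chen, Vasseur and Yu \cite{CVY}, who obtained non-unique continuous solutions of $2\times2$ conservation laws in one space dimension. In terms of potentials this is a case with $m=n=s=2$ and $r=1$. From their work we take the idea of pairing a characteristic wave with a corrector of quadratic size at twice the frequency. They assume that the part of the second harmonic which the corrector cannot remove is small. We need no such assumption, for a reason explained in Section \ref{sec ideas}.

\subsection{Comment on the cone $\cC(p)$}
Let $\cQ(p)$ be the closed convex cone generated by the vectors $q_p(a\otimes\xi^r)$, where $(a,\xi)$ is characteristic at $p$. The conclusion of Theorem \ref{thm criterion} for $\cK=\{(p,e)\}$ forces $e\in\cQ(p)$, by Proposition \ref{prop optimal}. At a generic non-elliptic jet with $s\le m+n-3$, the cone $\cC(p)$ is exactly the interior of $\cQ(p)$, by Lemma \ref{lem generic}. There the criterion is optimal up to the boundary of the cone.

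The criterion also covers isometric immersions. Let $\Phi=A^TA-g(x)$ with $m>n$ and $A$ injective. Every pair with $A^Ta=0$ is characteristic and persistent, and
\[
q_p(a\otimes\xi)=\xi\otimes\xi,\qquad \sigma_p(A\xi\otimes\xi)=A^TA\xi\otimes\xi+\xi\otimes A^TA\xi .
\]
If $e$ is positive definite, $\ell\ne0$ is symmetric and $\ell\cdot e\ge0$, then $\ell\xi\cdot\xi>0$ for some $\xi$. Choosing $c$ with $A^Tc=\xi$ gives \eqref{eq active}. So $\cC(p)$ contains the positive definite matrices, which is the usual shortness condition.

\subsection{Example}
Consider a solid containing four families of straight fibres, and prescribe the stretch of each family. This gives four equations for three unknown functions of three variables, which is the critical number.

\begin{theorem}\label{thm fibres}
Let $X_1,\dots,X_4$ span $\R^3$ and have sum zero. Let $\Omega\subset\R^3$ be a bounded convex domain, and let $K$ be a compact subset of
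\[
\Big\{e\in\R^4:\ 0<e_i<\sum_{j\ne i}e_j\ \text{ for } i=1,\dots,4\Big\}.
\]
There is $\delta_0>0$ such that, for all continuous $\delta:\Omega\to(0,\delta_0]$ and $e:\Omega\to K$, the identity is a uniform limit of $C^1$ embeddings $v:\Omega\to\R^3$ with
\[
|Dv\,X_i|^2=|X_i|^2+\delta e_i\qquad(i=1,\dots,4).
\]
\end{theorem}

With five families in general position, the system is elliptic at every invertible matrix.

\medskip
Section \ref{sec ideas} explains the two mechanisms behind the threshold. Section \ref{sec scheme} constructs one stage of the iteration, and Section \ref{sec induct} proves Theorem \ref{thm criterion}. Generic flexibility is established in Section \ref{sec flex}, and non-existence in Section \ref{sec nonexist}. Section \ref{sec example} treats the example. The appendix recalls the elliptic regularity that we use.

\section{Ideas of the proof}\label{sec ideas}

Suppose that the error $h-\Phi(ju)$ in an equation $\Phi(ju)=h$ has size $t$. Add an oscillation which changes $D^ru$ by
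\[
W=(b\,a\cos\theta+b^2c\cos2\theta)\otimes\xi^r,\qquad\theta=\lambda\,\xi\cdot x,
\]
where $(a,\xi)$ is characteristic and $b$ is of order $\sqrt t$. Then $\Phi$ changes by
\[
\tfrac12b^2q_p(a\otimes\xi^r)+b^2\Big[\tfrac12q_p(a\otimes\xi^r)+\sigma_p(c\otimes\xi^r)\Big]\cos2\theta+O(b^3).
\]
The first term is useful. The second is just as large, and it prevents uniform decay of the error. One would like to cancel it by the choice of $c$, as is done approximately in \cite{CVY}. But $c\mapsto\sigma_p(c\otimes\xi^r)$ has rank at most $m-1$, so this is impossible in general.

Our observation is that a single component has to be cancelled. We keep the normalized error in a Euclidean ball, and we push it inward where it reaches the boundary. Let $\ell$ be the outer normal there. The second condition in \eqref{eq active} lets us cancel the $\ell$-component of the bracket. The first condition then gives an inward displacement of order $b^2/t$ for every $\theta$. The remaining oscillation is tangent to the ball, and it affects the distance to the center only at order $b^4/t^2$. Thus the number of equations matters only through the supply of characteristic pairs.

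These pairs are cut out by $s$ equations on a manifold of dimension $m+n-2$, which explains the threshold. Above it, a generic system is elliptic at most jets, but a solution might have all its jets in the exceptional set. We show that a nowhere smooth solution would then produce a curve with tangents of the form $a\otimes\xi^r$ on which $\Phi$ vanishes to infinite order. Such curves do not exist generically.

The iteration needs the following uniform version of Definition \ref{def cone}.

\begin{lemma}\label{lem uniform}
Let $\cK$ be as in Theorem \ref{thm criterion}. There is $\kappa\in(0,1)$ such that, if $\dist((p,e),\cK)\le\kappa$, $|\ell|=1$ and $\ell\cdot e\ge-\kappa$, then there are a characteristic pair $(a,\xi)$ at $p$ and $c\in\R^m$ with
\begin{equation}\label{eq data}
\ell\cdot q_p(a\otimes\xi^r)\ge\kappa,\qquad\ell\cdot\sigma_p(c\otimes\xi^r)=1,\qquad|c|\le1/\kappa .
\end{equation}
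\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(p_k,e_k,\ell_k)$ for $\kappa=1/k$. Along a subsequence they converge to $(p,e,\ell)$, with $(p,e)\in\cK$ and $\ell\cdot e\ge0$. So $\ell$ is active at $p$. By persistence, the pair in \eqref{eq active} is a limit of characteristic pairs at $p_k$. For large $k$ these satisfy \eqref{eq data} with a bounded multiple of $c$, a contradiction.
\end{proof}

\section{Subsolutions and the approximation scheme}\label{sec scheme}

We fix $\cK$ and $\kappa$ as above, and a bound $M$ for $|e|$ on the $\kappa$-neighborhood of $\cK$. Constants depend only on $\Phi$, $\cK$, $\kappa$ and the dimensions. All jets in this section stay in a fixed bounded set, on which the derivatives of $\Phi$ are bounded.

\subsection{Subsolutions}
Fix continuous maps $h,e:\Omega\to\R^s$.

\begin{definition}
Let $t:\Omega\to(0,1]$ be continuous. A map $w\in C^r(\Omega,\R^m)$ is a \emph{subsolution of size $t$} if
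\[
|h-\Phi(jw)-te|<\kappa t\qquad\text{in }\Omega .
\]
\end{definition}

The purpose of this section is to reduce the size by a fixed factor.

\begin{proposition}\label{prop stage}
There is $\nu\in(0,1)$ with the following property. Let $w$ be a subsolution of size $t$ with $\dist((jw,e),\cK)\le\kappa$, and let $\ep:\Omega\to(0,\infty)$ be continuous. Then there is a subsolution $w'$ of size $\nu t$ such that
\[
|jw'-jw|\le3(n+1)\sqrt t,\qquad|D^i(w'-w)|\le\ep\quad(i<r).
\]
\end{proposition}

\subsection{Oscillations}
We use the standard corrugations of convex integration.

\begin{lemma}\label{lem osc}
Let $Q\subset\R^n$ be open, let $\alpha_1,\alpha_2\in C_c(Q,\R^m)$, and let $|\xi|=1$ and $\omega>0$. There are $\varphi\in C_c^\infty(Q,\R^m)$ and $\lambda>0$ such that $|D^i\varphi|\le\omega$ for $i<r$ and
\[
\big|D^r\varphi-(\alpha_1\cos\theta+\alpha_2\cos2\theta)\otimes\xi^r\big|\le\omega,\qquad\theta=\lambda\,\xi\cdot x .
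\]
\end{lemma}

\begin{proof}
Choose $\tilde\alpha_k\in C^\infty_c(Q,\R^m)$ with $|\tilde\alpha_k-\alpha_k|\le\omega/4$. Set
\[
\varphi=\sum_{k=1,2}(k\lambda)^{-r}\,\tilde\alpha_k\cos(k\lambda\,\xi\cdot x-r\pi/2),
\]
and take $\lambda$ large.
\end{proof}

\subsection{First and second order correction}
The direction $\xi$ will be frozen at a jet $p_0$, but it will be used at nearby jets where it need not be characteristic. The next lemma allows for this.

\begin{lemma}\label{lem loop}
There are $\tau_0,C_1>0$ with the following property. Let $(a,\xi,c)$ be given by Lemma \ref{lem uniform} at $(p_0,\ell_0)$. Suppose that
\[
0<\rho\le\tau\le\tau_0,\qquad|p-p_0|\le(3n+1)\rho,\qquad|\ell|=1,\qquad|\ell-\ell_0|\le\tau .
\]
There are $\hat a,\hat c\in\R^m$, given by continuous functions of $(p,\ell)$, such that for all $b\in[0,\rho]$ and $\theta\in\R$ the quantities
\[
W=(b\,\hat a\cos\theta+b^2\hat c\cos2\theta)\otimes\xi^r,\qquad\Delta=\Phi(p+W)-\Phi(p)
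\]
satisfy
\begin{equation}\label{eq loop}
|W|\le2b,\qquad|\Delta|\le C_1\rho\,b,\qquad\ell\cdot\Delta\ge\kappa b^2/8 .
\end{equation}
\end{lemma}

\begin{proof}
For $v\in\R^m$ write $\sigma(v)=\sigma_p(v\otimes\xi^r)$ and $q(v)=q_p(v\otimes\xi^r)$. Since $(a,\xi)$ is characteristic at $p_0$, \eqref{eq data} gives
\[
|\sigma(a)|\le C\rho,\qquad|\ell\cdot\sigma(c)-1|\le C\tau,\qquad\ell\cdot q(a)\ge\kappa-C\tau .
\]
For $\tau_0$ small we may define
\[
c'=\frac{c}{\ell\cdot\sigma(c)},\qquad\hat a=a-(\ell\cdot\sigma(a))\,c',\qquad\beta=\ell\cdot q(\hat a),\qquad\hat c=-\frac\beta2\,c'.
\]
Then $\ell\cdot\sigma(\hat a)=0$ and $\ell\cdot\sigma(\hat c)=-\beta/2$. Moreover $|\hat a-a|+|\sigma(\hat a)|\le C\rho$, $|\hat c|\le C$ and $\beta\ge\kappa/2$. Hence $|W|\le2b$, after decreasing $\tau_0$. By Taylor's formula,
\[
\Delta=b\,\sigma(\hat a)\cos\theta+b^2\sigma(\hat c)\cos2\theta+b^2q(\hat a)\cos^2\theta+O(b^3).
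\]
Since $b\le\rho$, this gives $|\Delta|\le C_1\rho b$. Finally,
\[
\ell\cdot\Delta=\beta b^2\big(\cos^2\theta-\tfrac12\cos2\theta\big)+O(b^3)=\tfrac12\beta b^2+O(b^3)\ge\kappa b^2/8
\]
if $\tau_0$ is small.
\end{proof}

\subsection{Localization}\label{subsec loc}
We begin the proof of Proposition \ref{prop stage}. Put $C_2=n(C_1+1)+1$ and $c_0=\kappa^2/16$. Fix first $\tau\in(0,\min(\tau_0,1)]$ and then $\mu\in(0,1/2]$ so that
\begin{equation}\label{eq param}
2C_2\tau\le\kappa,\qquad C_1^2\tau^2\le c_0,\qquad\big(\kappa+2\mu(M+1)\big)^2<\kappa^2+c_0\tau^2 .
\end{equation}
Let $\nu=1-\mu$, $t'=\nu t$ and $\rho=\tau\sqrt{t'}$. Define
\[
Z(x,p)=\frac{h(x)-\Phi(p)}{t'(x)}-e(x),\qquad z(x)=Z(x,jw(x)).
\]
We must achieve $|Z(x,jw'(x))|<\kappa$. The hypothesis on $w$ reads $|\nu z-\mu e|<\kappa$. It implies
\begin{equation}\label{eq z bound}
|z|\le\kappa+2\mu(M+1).
\end{equation}

Let $S=\{x\in\Omega:|z(x)|\ge\kappa\}$, a relatively closed set. For $x_0\in S$ put $\ell_0=z(x_0)/|z(x_0)|$. Then $\nu\kappa-\mu\,\ell_0\cdot e(x_0)<\kappa$, that is, $\ell_0\cdot e(x_0)>-\kappa$. So Lemma \ref{lem uniform} provides $(a,\xi,c)$ at $p_0=jw(x_0)$ and $\ell_0$. Choose a ball $B_{x_0}\subset\Omega$ around $x_0$ on which
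\begin{equation}\label{eq ball}
|jw(x)-p_0|\le\rho(x),\qquad|z(x)-z(x_0)|\le\tau^2 .
\end{equation}

These balls and $\Omega\setminus S$ cover $\Omega$. This cover has a locally finite refinement by open sets with compact closure in $\Omega$, which splits into $n+1$ families of pairwise disjoint sets. For instance, take the open stars of the barycenters in the barycentric subdivision of a fine triangulation, grouped by the dimension of the simplex. Choose continuous $\chi_Q\ge0$, compactly supported in the members $Q$ of the refinement, with $\sum\chi_Q^2=1$.

Now discard the sets which do not meet $S$, and call the remaining families $\cP_0,\dots,\cP_n$. Each remaining $Q$ lies in some $B_{x_0}$, and we attach to it the data $(p_0,\ell_0,a,\xi,c)$ of that ball. Summing over the remaining sets, define
\[
g=\kappa^2-|z|^2+c_0\tau^2\sum_Q\chi_Q^2 .
\]
This function is continuous and positive. Off $S$ we have $|z|<\kappa$. On $S$ the sum equals $1$, and we use \eqref{eq z bound} and \eqref{eq param}.

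\subsection{Iteration over the families}
We construct $w_0=w,w_1,\dots,w_{n+1}$ so that, with $z_i=Z(\cdot,jw_i)$,
\begin{gather}
|jw_i-jw|\le3i\rho,\qquad|z_i-z|\le i(C_1+1)\tau^2,\label{eq ind1}\\
|z_i|^2\le|z|^2-c_0\tau^2\sum_{k<i}\sum_{Q\in\cP_k}\chi_Q^2+\frac{i\,g}{n+2}.\label{eq ind2}
\end{gather}
Suppose that $w_i$ is given for some $i\le n$, and let $x\in Q\in\cP_i$. By \eqref{eq ball} and \eqref{eq ind1}, the jet $p=jw_i(x)$ satisfies $|p-p_0|\le(3n+1)\rho(x)$, and $|z_i(x)-z(x_0)|\le C_2\tau^2$. Since $|z(x_0)|\ge\kappa$, the first condition in \eqref{eq param} gives
\[
|z_i(x)|\ge\kappa/2,\qquad|\ell-\ell_0|\le2C_2\tau^2/\kappa\le\tau,\qquad\text{where }\ell=z_i(x)/|z_i(x)| .
\]
Apply Lemma \ref{lem loop} with $b=\chi_Q(x)\rho(x)$. We have $Z(x,p+W)=z_i-\Delta/t'$. By \eqref{eq loop}, $|\Delta|/t'\le C_1\tau^2\chi_Q$, and for every $\theta$,
\begin{align*}
|Z(x,p+W)|^2&=|z_i|^2-2|z_i|\frac{\ell\cdot\Delta}{t'}+\frac{|\Delta|^2}{t'^2}\\
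&\le|z_i|^2-\frac{\kappa^2}{8}\tau^2\chi_Q^2+C_1^2\tau^4\chi_Q^2\ \le\ |z_i|^2-c_0\tau^2\chi_Q^2 .
\end{align*}

The functions $\alpha_1=b\hat a$ and $\alpha_2=b^2\hat c$ are continuous in $x$ and compactly supported in $Q$. Let $\varphi_Q$ be given by Lemma \ref{lem osc}, with an accuracy $\omega_Q$, and put
\[
w_{i+1}=w_i+\sum_{Q\in\cP_i}\varphi_Q .
\]
The sum is locally finite and its terms have disjoint supports. On $Q$, the jet $jw_{i+1}(x)$ differs from $p+W$, with $\theta=\lambda\,\xi\cdot x$, by $O(\omega_Q)$. The functions $\rho,g,t',\ep$ have positive minima on $\overline Q$. So for $\omega_Q$ small, \eqref{eq ind1} and \eqref{eq ind2} hold for $i+1$, and $|D^k\varphi_Q|\le\ep/(n+1)$ for $k<r$.

Let $w'=w_{n+1}$. Then \eqref{eq ind2} gives $|z_{n+1}|^2\le\kappa^2-g/(n+2)<\kappa^2$, and \eqref{eq ind1} gives the bound on $jw'-jw$. This proves Proposition \ref{prop stage}.\qed

\section{Induction and convergence}\label{sec induct}

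\subsection{Proof of Theorem \ref{thm criterion}}
Let $C_0=3(n+1)/(1-\sqrt\nu)$, and choose $\delta_0\le\kappa/2$ with $C_0\sqrt{\delta_0}\le\kappa/2$. Put $h=\Phi(ju)+\delta e$. Then $u_0=u$ is a subsolution of size $\delta$. Proposition \ref{prop stage} gives subsolutions $u_k$ of size $\nu^k\delta$ with
\[
|ju_{k+1}-ju_k|\le3(n+1)\nu^{k/2}\sqrt\delta,\qquad|D^i(u_{k+1}-u_k)|\le2^{-k-1}\ep\quad(i<r).
\]
It applies at every step, because $|ju_k-ju|\le C_0\sqrt\delta\le\kappa/2$. The jets $ju_k$ converge uniformly, so $u_k$ converges to a $C^r$ map $v$ which satisfies the stated bounds. Since $|h-\Phi(ju_k)|\le(M+1)\nu^k$, we have $\Phi(jv)=h$.\qed

\subsection{Flexibility}

\begin{proposition}\label{prop flex}
If $\Phi(p)=0$ and $\cC(p)\ne\emptyset$, the system is flexible at $p$.
\end{proposition}

\begin{proof}
Let $e_0\in\cC(p)$, and apply Theorem \ref{thm criterion} to $\cK=\{(p,e_0)\}$. For every $\ell\neq0$, one of $\pm\ell$ is active, so $\ell\cdot\sigma_p\ne0$. Hence $\sigma_p$ is onto. For every small constant $\delta>0$ there is therefore a jet $p_\delta=p+O(\delta)$ with $\Phi(p_\delta)=-\delta e_0$.

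Take $\gamma\in(0,\delta)$ so small that $|\Phi+\delta e_0|\le\delta\delta_0/2$ within distance $\gamma$ of $p_\delta$. If $B$ is a small ball around the base point of $p_\delta$, the maps $u\in C^r(\overline B,\R^m)$ with $|ju-p_\delta|<\gamma$ on $\overline B$ form a nonempty open set. For small $\delta$ the theorem applies to each of them with $e=-\Phi(ju)/\delta$. It gives solutions arbitrarily close to $u$ in $C^{r-1}$, whose jets are within $O(\sqrt\delta)$ of $p$.
\end{proof}

\subsection{Optimality of the cone}
The following is an instance of Tartar's argument for quadratic forms \cite{Tartar}.

\begin{proposition}\label{prop optimal}
If the conclusion of Theorem \ref{thm criterion} holds for $\cK=\{(p,e)\}$, then $e\in\cQ(p)$.
\end{proposition}

\begin{proof}
Let $\ell\cdot q_p(a\otimes\xi^r)\le0$ for all characteristic pairs. We must show that $\ell\cdot e\le0$. Given $\gamma>0$, compactness provides $L$ such that
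\[
F(W):=-\ell\cdot q_p(W)+\gamma|W|^2+L|\sigma_p(W)|^2\ge0\qquad\text{for all }W=a\otimes\xi^r .
\]
For small constant $\delta$, take a polynomial $u$ and a ball on which $|ju-p|\le\delta$. Let $v_k\to u$ in $C^{r-1}$ be the corresponding solutions. Then $W_k=D^r(v_k-u)$ is bounded by $C_0\sqrt\delta$ and tends weakly to zero. By Taylor's formula,
\[
\delta e=\sigma_p(W_k)+q_p(W_k)+O(\delta^{3/2})+o(1)\qquad(k\to\infty).
\]
In particular $|\sigma_p(W_k)|\le C\delta+o(1)$. Let $\psi$ be a test function in the ball with $\int\psi^2=1$. Plancherel's theorem, applied to $\psi(v_k-u)$, gives $\liminf\int\psi^2F(W_k)\ge0$. Hence
\[
\delta\,\ell\cdot e\le\gamma C_0^2\delta+CL\delta^2+C\delta^{3/2}.
\]
Divide by $\delta$, and let $\delta\to0$ and then $\gamma\to0$.
\end{proof}

\section{Flexibility up to the critical number}\label{sec flex}

\subsection{Proof of Theorem \ref{thm critical}(ii)}
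First let $s=m+n-2$. Identify $a\in\R^m$ and $\xi\in\R^n$ with polynomials in one variable of degree less than $m$ and $n$. For $i,j\in\{1,\dots,s\}$, let $L_{ij}$ be the linear form on $\cA$ with
\[
L_{ij}(a\otimes\xi^r)=a(i)\,\xi(j)\,\xi(0)^{r-1}.
\]
Reading indices modulo $s$, consider the system
\[
\Phi^0_j=L_{jj}(A)+L_{j-1,j}(A)^2\qquad(j=1,\dots,s)
\]
at the jet $0$. Let $I_k\subset\{1,\dots,s\}$ be the cyclic interval of length $m-1$ starting at $k$. Its complement has $n-1$ elements. Let $a_k$ and $\xi_k$ be unit vectors proportional to $\prod_{i\in I_k}(T-i)$ and $\prod_{i\notin I_k}(T-i)$. Denote the standard basis of $\R^s$ by $E_1,\dots,E_s$.

The pair $(a_k,\xi_k)$ is characteristic, since $a_k(j)\xi_k(j)=0$ for all $j$. By interpolation, the variations of $a$ produce all the vectors $E_j$ with $j\in I_k$, and the variations of $\xi$ produce all those with $j\notin I_k$. So the pair is regular, and $\sigma_0(c_k\otimes\xi_k^r)=E_k$ for some $c_k$. Next, $L_{j-1,j}(a_k\otimes\xi_k^r)\ne0$ exactly when $j-1\notin I_k$ and $j\in I_k$, that is, when $j=k$. Thus $q_0(a_k\otimes\xi_k^r)$ is a positive multiple of $E_k$. If $s<m+n-2$, we keep the first $s$ equations and the first $s$ pairs, and all these properties remain true.

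Let $e=(1,\dots,1)$. Every unit vector $\ell$ with $\ell\cdot e\ge0$ has a component $\ell_k\ge c_s$, where $c_s>0$ depends only on $s$. So both expressions in \eqref{eq active} are bounded below, uniformly in $\ell$, for the data $(a_k,\xi_k,c_k)$.

Now let $\Phi$ be $C^2$ close to $\Phi^0$ near $0$. Since $\sigma_0$ is onto, $\Phi$ has a zero $p$ close to $0$. The implicit function theorem gives regular characteristic pairs at $p$ close to the $(a_k,\xi_k)$. The lower bounds survive, so $e\in\cC(p)$. Proposition \ref{prop flex} concludes the proof.\qed

\subsection{Generic symbols}

\begin{lemma}\label{lem generic}
Let $s\le m+n-3$. In the space of pairs $(\sigma,q)$, consisting of a linear and a quadratic map $\cA\to\R^s$, there is a closed semialgebraic set $\mathcal B$ of positive codimension with the following property. If $p$ is not elliptic and $(\sigma_p,q_p)\notin\mathcal B$, then $\cC(p)$ is the interior of $\cQ(p)$ and is nonempty.
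\end{lemma}

\begin{proof}
\emph{Step 1. Choice of $\sigma$.}
The complex tensors $a\otimes\xi^r$ define a smooth irreducible projective variety $X$ of dimension $m+n-2$, which spans the projective space of $\cA\otimes\mathbb C$. We use Bertini's theorems in the following form \cite[Theorem 17.16 and Proposition 18.10]{Harris}. A general hyperplane meets a smooth irreducible spanning variety of dimension at least two transversally, and the section is irreducible and spans the hyperplane. We may apply this $s$ times. So for $\sigma$ outside a proper algebraic set:
\begin{enumerate}[label=(\alph*)]
\item $\sigma$ is onto, and its projectivized complex kernel meets $X$ transversally in an irreducible variety $X_\sigma$ which spans that kernel.
\end{enumerate}
Let $d=\dim S^r\ge n$. Since $(m-1)n\ge m+n-2$ and $mn\ge2(m+n-2)$, we have
\begin{equation}\label{eq dim}
\dim\ker\sigma=md-s>\max(d,s).
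\end{equation}
After enlarging the exceptional algebraic set, we also have:
\begin{enumerate}[label=(\alph*),resume]
\item the projection of $\ker\sigma\subset\R^m\otimes S^r$ onto its first $S^r$ component is surjective.
\end{enumerate}

\emph{Step 2. The real characteristic pairs.}
Suppose that the set $\Lambda$ of characteristic pairs of such a $\sigma$ is nonempty. By transversality all of them are regular. A nonempty open subset of $\Lambda$ gives a real submanifold of $X_\sigma$, made of real points, whose real dimension is $\dim_{\mathbb C}X_\sigma$. It is Zariski dense because $X_\sigma$ is irreducible. So the tensors $a\otimes\xi^r$ coming from any nonempty open subset of $\Lambda$ span $\ker\sigma$.

Let $\ell\ne0$. The space $H=\{\eta\in S^r:\ell\cdot\sigma(c\otimes\eta)=0\text{ for all }c\}$ is proper, since $\sigma$ is onto. If $\xi^r\in H$ on a nonempty open subset of $\Lambda$, then $\ker\sigma\subset\R^m\otimes H$, which contradicts (b). Hence the second condition in \eqref{eq active} can be met on a dense subset of $\Lambda$.

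\emph{Step 3. Choice of $q$.}
By \eqref{eq dim} there are $s$ linearly independent characteristic tensors. A quadratic map can take arbitrary values on them. So the maps $q$ whose values on the characteristic tensors fail to span $\R^s$ form a proper algebraic set.

Consider the pairs $(\sigma,q)$ for which $\sigma$ is exceptional, or for which $\Lambda\neq\emptyset$ and spanning fails. They form a semialgebraic set, which has measure zero by Fubini's theorem. Let $\mathcal B$ be its closure. It is semialgebraic and has the same dimension \cite{BCR}.

\emph{Step 4. The cone.}
If $p$ is as in the statement, then $\cQ(p)$ has nonempty interior by Step 3. Let $e$ be an interior point, and let $\ell\ne0$ satisfy $\ell\cdot e\ge0$. Then $\ell$ cannot be nonpositive on $\cQ(p)$. So the first condition in \eqref{eq active} holds on a nonempty open subset of $\Lambda$. By Step 2, $\ell$ is active. Conversely, if $e$ is not an interior point, there is $\ell\ne0$ with $\ell\cdot e\ge0$ which is nonpositive on $\cQ(p)$. This $\ell$ is not active.
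\end{proof}

\subsection{Proof of Theorem \ref{thm dichotomy} and Corollary \ref{cor odd}}
In the space of $2$-jets of $\Phi$, the conditions $\Phi(p)=0$ and $(\sigma_p,q_p)\in\mathcal B$ define a finite union of submanifolds of codimension at least $s+1$. By Thom's transversality theorem \cite{GG}, the $2$-jet of a generic $\Phi$ is transversal to these submanifolds and to $\{\Phi=0\}$. Then $\cR$ is a manifold of codimension $s$, and the jets $p\in\cR$ with $(\sigma_p,q_p)\in\mathcal B$ form a closed nowhere dense subset of $\cR$.

By Lemma \ref{lem generic} and Proposition \ref{prop flex}, the system is flexible on a dense subset of the interior of the non-elliptic set. By Definition \ref{def flex}, the flexible jets form a closed set. This proves the first assertion.

If $p$ is elliptic and $U$ is small, Lemma \ref{lem elliptic} shows that every $C^{r-1}$ limit of solutions with jets in $U$ is a solution with jets in $\overline U$. Since $\sigma\ne0$ on $\overline U$, such solutions cannot fill an open subset of $C^r(\overline B,\R^m)$. So the system is not flexible at $p$.

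In the corollary we have $s\le n-1\le m+n-3$. For fixed $a$, the map $\xi\mapsto\sigma_p(a\otimes\xi^r)$ from the unit sphere of $\R^n$ to $\R^s$ is odd. It has a zero by the Borsuk--Ulam theorem, so no jet is elliptic. The absence of smooth solutions is Theorem \ref{thm critical}(i), proved next.\qed

\section{Non-existence above the critical number}\label{sec nonexist}

\subsection{Counting}

\begin{lemma}\label{lem count}
Let $P$ be a manifold of dimension less than $N$, and let $\Phi\mapsto F_\Phi$ be a continuous linear map from $C^\infty(J,\R^s)$ to $C^\infty(P,\R^N)$. Suppose that there is a finite dimensional space $E\subset C^\infty(J,\R^s)$ such that $\Theta\mapsto F_\Theta(\pi)$ maps $E$ onto $\R^N$ for every $\pi\in P$. Then $F_\Phi$ has no zero for generic $\Phi$.
\end{lemma}

\begin{proof}
For fixed $\Phi$, the set $\{(\pi,\Theta)\in P\times E:F_{\Phi+\Theta}(\pi)=0\}$ is a manifold of dimension less than $\dim E$. Its projection to $E$ has measure zero, so the property is dense. Having no zero on a given compact subset of $P$ is an open condition. Exhaust $P$ by compact sets.
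\end{proof}

\begin{proof}[Proof of Theorem \ref{thm critical}(i)]
Let $P$ be the space of $(r+k)$-jets of maps $u$, and let $F_\Phi$ be the $k$-jet of $\Phi(ju)$ at the base point. Let $E$ consist of the polynomials in $x$ of degree at most $k$. Here
\[
\dim P=n+m\binom{n+r+k}{n},\qquad N=s\binom{n+k}{n}.
\]
If $s>m$, then $\dim P<N$ for large $k$. So a generic system has no $C^{r+k}$ solution.
\end{proof}

\subsection{Regularity without ellipticity}
Let $\cS=\{a\otimes\xi^r:|a|=|\xi|=1\}$. This is a compact submanifold of $\cA$ of dimension $m+n-2$. An \emph{$\cS$-curve} is a smooth curve $\gamma(t)=p+\int_0^tW$, defined near $t=0$, where $W$ takes values in $\cS$.

\begin{proposition}\label{prop finite type}
Suppose that $\Phi\circ\gamma$ vanishes to infinite order at $t=0$ for no $\cS$-curve $\gamma$. Then every classical solution is smooth on a dense open subset of its domain.
\end{proposition}

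The proof adds equations until no new one can be found. It is in the spirit of the finite type arguments of Diederich and Forn\ae ss \cite{DF}.

\begin{proof}
Suppose that a solution $u$ is smooth on no open subset of a ball $\Omega$. Let $\Gamma=ju(\Omega)$. Since $ju$ is a homeomorphism onto $\Gamma$, shrinking $\Omega$ replaces $\Gamma$ by a relatively open subset.

\emph{Step 1. A maximal system.}
For $p\in\Gamma$, let $I_p$ be the set of germs at $p$ of smooth functions on $J$ which vanish on $\Gamma$. Choose $p_0\in\Gamma$ at which the dimension $N\ge0$ of $\{df(p):f\in I_p\}$ is largest. Take $\Psi=(f_1,\dots,f_N)$ with $f_i\in I_{p_0}$ and independent differentials at $p_0$. After shrinking $\Omega$, we have $\Psi=0$ on $\Gamma$, and the $df_i$ are independent on $\Gamma$. By maximality,
\begin{equation}\label{eq span}
df(p)\in\operatorname{span}\{df_1(p),\dots,df_N(p)\}\qquad\text{for all }p\in\Gamma,\ f\in I_p .
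\end{equation}
The map $u$ solves $\Psi(ju)=0$ and is nowhere smooth. By Lemma \ref{lem elliptic}, the kernel of $D_A\Psi(p)$ meets $\cS$ for every $p\in\Gamma$.

\emph{Step 2. A vector field.}
The linear maps $\sigma:\cA\to\R^N$ whose kernel meets $\cS$ form a semialgebraic set. By semialgebraic choice and stratification \cite{BCR}, it is a finite union of smooth locally closed submanifolds $\Sigma$, each carrying a smooth map $W:\Sigma\to\cS$ with $\sigma(W(\sigma))=0$.

Their preimages under $x\mapsto D_A\Psi(ju(x))$ are finitely many locally closed sets covering $\Omega$. One of them has an interior point. After shrinking $\Omega$, we may thus assume that $D_A\Psi(\Gamma)\subset\Sigma$ for a single $\Sigma$. Shrinking again, let $\Pi$ be a smooth retraction onto $\Sigma$ defined near $D_A\Psi(\Gamma)$. Define
\[
V(p)=W\big(\Pi(D_A\Psi(p))\big)\in\cS
\]
on a neighborhood of $\Gamma$. We regard $V$ as a smooth vector field on $J$ whose $x$ and $y$ components vanish.

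\emph{Step 3. Tangency of infinite order.}
On $\Gamma$ we have $Vf_i=0$ for all $i$. By \eqref{eq span}, if a smooth function $f$ vanishes on $\Gamma$, then so does $Vf$. By induction, $V^k\Phi=0$ on $\Gamma$ for every $k\ge0$. An integral curve of $V$ starting on $\Gamma$ is therefore an $\cS$-curve along which $\Phi$ vanishes to infinite order. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm critical}(iii)}
Let $s\ge m+n-1$ and $k=\dim J$. Let $P$ be the product of $J$ with the manifold of $(k-1)$-jets at $0$ of curves $W$ in $\cS$. A point of $P$ determines the $k$-jet of the $\cS$-curve $\gamma=p+\int_0^tW$. Let $F_\Phi$ be the $k$-jet of $\Phi\circ\gamma$ at $0$. Then
\[
\dim P=k+k(m+n-2)<(k+1)s=N .
\]
Since $\gamma'(0)\ne0$, some affine function on $J$ restricts to $t+O(t^2)$ along $\gamma$. Its powers show that the polynomials of degree at most $k$ realize every value of $F$. By Lemma \ref{lem count}, a generic $\Phi$ satisfies the hypothesis of Proposition \ref{prop finite type}. Every classical solution is then smooth on some nonempty open set. Since $s>m$, this is generically impossible by part (i).\qed

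\section{Proof of Theorem \ref{thm fibres}}\label{sec example}

Let $\Phi_i=|AX_i|^2$ for $i=1,\dots,4$. The components of $\sigma$ and $q$ are
\[
\sigma(c\otimes\xi)_i=2(AX_i\cdot c)(\xi\cdot X_i),\qquad q(a\otimes\xi)_i=|a|^2(\xi\cdot X_i)^2 .
\]
Any three of the $X_i$ are independent. For $\{i,j,k,l\}=\{1,2,3,4\}$ and $A$ near the identity, take $a\perp AX_i,AX_j$ and $\xi\perp X_k,X_l$. This pair is characteristic, and it can be chosen continuously in $A$, so it is persistent. Since the $X_i$ have sum zero, $\xi\cdot X_i=-\xi\cdot X_j\ne0$. Hence $q(a\otimes\xi)$ is a positive multiple of $E_i+E_j$.

The six vectors $E_i+E_j$ are the vertices of the polytope $\{e\in[0,1]^4:\sum e_i=2\}$. So the set in the statement is the interior of the cone they generate. If $e$ lies in this set, $\ell\ne0$ and $\ell\cdot e\ge0$, then $\ell_i+\ell_j>0$ for some $i\neq j$. For the corresponding pair at $A=I$,
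\[
\ell\cdot\sigma(c\otimes\xi)=2(\xi\cdot X_i)\,(\ell_iX_i-\ell_jX_j)\cdot c ,
\]
which is nonzero for some $c$. So $\ell$ is active.

Apply Theorem \ref{thm criterion} with $u(x)=x$ and $\cK=\{(x,x,I):x\in\overline\Omega\}\times K$. Decrease $\delta_0$ so that $C_0\sqrt{\delta_0}\le1/2$. Then $|Dv-I|\le1/2$ on the convex set $\Omega$, so $v$ is an embedding.\qed

\begin{remark}
The proof of Theorem \ref{thm critical}(i) perturbs the system only by polynomials in $x$. Hence, if $K$ has interior, there are smooth data $\delta,e$ in Theorem \ref{thm fibres} for which no solution is smooth on any open set.
\end{remark}

\appendix

\section{Elliptic regularity}

The following fact is standard; see \cite{Morrey} for determined systems. We recall the argument, since we use it with an arbitrary number of equations.

\begin{lemma}\label{lem elliptic}
Let $\Psi$ be a smooth $\R^N$-valued map near $p_0\in J$, and suppose that $\ker D_A\Psi(p_0)$ does not meet $\cS$. There is a neighborhood $U$ of $p_0$ such that every $C^r$ solution of $\Psi(ju)=0$ with jets in $U$ is smooth. On a fixed ball, these solutions satisfy uniform interior $C^{r,1/2}$ bounds.
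\end{lemma}

\begin{proof}
Let $\sigma=D_A\Psi(p_0)$. The symbol $a\mapsto\sigma(a\otimes\xi^r)$ is injective for $\xi\ne0$, so it has a left inverse which is smooth and homogeneous in $\xi$. The Calder\'on--Zygmund and Schauder estimates give
\begin{equation}\label{eq CZ}
\|D^rf\|\le C\|\sigma(D^rf)\|
\end{equation}
for compactly supported $f$, both in the $L^{2n}$ norm and in the $C^{1/2}$ seminorm.

Take $U$ small and convex. A difference quotient $f$ of $u$ satisfies $B(x)D^rf=G$, where $B$ is an average of values of $D_A\Psi$ on $U$. So $B$ is uniformly close to $\sigma$. The function $G$ and the derivatives $D^if$, $i<r$, are bounded independently of the increment and of $u$. Apply \eqref{eq CZ} to $f$ times a cutoff, and absorb the term containing $B-\sigma$. This gives a uniform bound for $u$ in $W^{r+1,2n}_{\rm loc}\subset C^{r,1/2}_{\rm loc}$.

Now $B$, $G$ and $D^if$, $i<r$, are locally bounded in $C^{1/2}$. The same argument in that space, with interpolation for the lower order terms, gives $u\in C^{r+1,1/2}_{\rm loc}$. Differentiating the equation and repeating this step gives $u\in C^\infty$.
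\end{proof}

\end{document}
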